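\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rk}{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\La}{\Lambda}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\risk}{\mathrm{risk}}
\newcommand{\mr}{\mathrm{mr}}
\newcommand{\mrl}{\mathrm{mr}_{\mathrm{lin}}}

\title{Minimax Recovery from Gaussian Data in Hilbert Spaces:\\
Regularize, but at what Cost?}
\author{Claude}
\date{Autonomous unpublished manuscript}

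\begin{document}
\maketitle

\begin{abstract}
An element of a Hilbert space is known to lie in an ellipsoid and is observed through linear functionals corrupted by Gaussian noise.
A linear image of this element is to be estimated in mean square.
In two classical situations, the risk of the best linear map exceeds the minimax risk by at most the Ibragimov--Hasminskii constant $\mu_* \le 1.25$:
when the image is a scalar, and when the ellipsoid, the observations, and the loss are diagonal in a common basis.
For general operators, earlier work gives the factor $4$.
This article shows that the factor $\mu_*$, which cannot be lowered, is valid for all operators, in finite and in infinite dimensions.
The proof starts from the semidefinite program that selects the optimal regularization.
The eigenvectors of its solution span a box inscribed in the ellipsoid,
and the optimality conditions split the risk into one-dimensional problems along the edges of this box.
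It is also shown that the factor $\mu_*$ fails for an intersection of two ellipsoids and for randomly chosen observations.
\end{abstract}

\section{Introduction}

\subsection{Background on linear and nonlinear recovery}

Suppose that an unknown object $f$ belongs to a model set $\cK$
and that one has access to inaccurate values of some linear functionals of $f$.
A recovery map turns these values into an approximation of $f$, or of a quantity $Qf$ derived from it.
Linear recovery maps are attractive because they can be optimized offline and applied at little cost.
One would therefore like to know how much accuracy is lost by ignoring all the other maps.

Optimal Recovery treats the inaccuracies as deterministic.
In Hilbert spaces, with an ellipsoidal model set and errors bounded in $\ell_2$, nothing is lost:
a linear map obtained by regularization has minimal worst-case error \citep{MM79}.
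\citet{FL23} identified its parameter through the multipliers of a semidefinite program,
namely the one that computes the lower bound valid for all maps.

Statistics treats the inaccuracies as Gaussian, and then something is lost already on the real line.
Consider estimating $t \in [-1,1]$ from $\tau t + \xi$, where $\tau \ge 0$ is known and $\xi$ is standard normal.
The minimax risk is
\[
\rho(\tau) := \inf_{\delta: \bR \to \bR} \; \sup_{|t| \le 1} \bE \big( t - \delta(\tau t + \xi) \big)^2,
\]
whereas the best linear $\delta$ has risk $1/(1+\tau^2)$.
The largest possible ratio,
\begin{equation}
\label{DefMu}
\mu_* := \sup_{\tau \ge 0} \mu(\tau),
\qquad \mbox{where} \quad
\mu(\tau) := \frac{1}{(1+\tau^2) \rho(\tau)},
\end{equation}
is called the Ibragimov--Hasminskii constant, after \citet{IH84}.
\citet{DLM90} showed that $\mu_* \le 1.25$.
Its numerical value is about $1.247$.

\subsection{The specific problem}

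Let $H$ and $Z$ be separable real Hilbert spaces.
The model set is the ellipsoid
\begin{equation}
\label{Model}
\cK = \{ f \in H : \|Rf\| \le 1 \},
\end{equation}
where $R$ is a bounded linear map from $H$ into a Hilbert space.
The map $R$ may have a kernel.
For instance, a multiple of the orthogonal projector onto $\cV^\perp$ gives the approximability set
$\{ f : {\rm dist}(f,\cV) \le \varepsilon \}$ used by \citet{FL23}.
The data are
\[
y = \La f + \xi \in \bR^m,
\]
where $\La: H \to \ell_2^m$ is a known bounded linear map and $\xi$ has independent standard normal entries.
A noise level, or a known invertible covariance matrix, can be absorbed in $\La$.
We allow $m = \infty$, which is the white noise model.
The quantity to be recovered is $Qf$, where $Q: H \to Z$ is bounded and linear.

The risk of a measurable map $\Delta: \bR^m \to Z$ is
\[
\risk(\Delta) := \sup_{f \in \cK} \bE \| Qf - \Delta(\La f + \xi) \|^2 .
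\]
By a linear map, we mean a Hilbert--Schmidt operator $\Delta: \ell_2^m \to Z$.
When $m = \infty$, it acts on $y$ through the almost surely convergent series $\sum_j y_j \Delta e_j$,
with $(e_j)$ the canonical basis.
Writing $\|\cdot\|_F$ for the Hilbert--Schmidt norm, the risk of a linear map is
\begin{equation}
\label{LinRisk}
\risk(\Delta) = \sup_{f \in \cK} \|(Q - \Delta \La) f\|^2 + \|\Delta\|_F^2 .
\end{equation}
The two quantities to be compared are the minimax risks
\[
\mr := \inf_{\Delta \text{ measurable}} \risk(\Delta)
\qquad \mbox{and} \qquad
\mrl := \inf_{\Delta \text{ linear}} \risk(\Delta).
\]

The inequality $\mrl \le \mu_* \mr$ is known when $Z = \bR$ \citep{Don94},
and when $R^*R$, $\La^*\La$, and $Q^*Q$ are diagonal in a common basis \citep{DLM90}.
Many ordinary problems fit neither description.
In kernel regression, for example, $\La$ evaluates $f$ at given points
and $Q$ embeds $H$ into $L_2(P)$ for a test distribution $P$,
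so $\La^*\La$ and $Q^*Q$ have no reason to commute.
The problem addressed here is whether the constant $\mu_*$ survives for arbitrary $R$, $\La$, and $Q$.

\subsection{Main results}

One definition is needed.
A \emph{framed box} in $\cK$ is a finite list of pairs $(h_1,z_1),\ldots,(h_k,z_k) \in H \times Z$ such that
\[
\sum_{i=1}^k t_i h_i \in \cK \quad \mbox{for all } t \in [-1,1]^k
\qquad \mbox{and} \qquad
(z_1,\ldots,z_k) \mbox{ is orthonormal}.
\]
Its \emph{value} is the number
\begin{equation}
\label{Value}
\sum_{i=1}^k \frac{\langle Q h_i, z_i \rangle^2}{1 + \|\La h_i\|^2},
\end{equation}
understood as zero if $k=0$.
Of the four statements below, the first two concern one ellipsoid and the last two concern what lies beyond it.
\begin{enumerate}
\item[{\bf O1.}]
For the model set \eqref{Model}, the risk $\mrl$ equals the supremum of the values of all framed boxes in $\cK$.
In finite dimensions and for injective $R$, one semidefinite program yields both an optimal regularization map and an extremal framed box.

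\item[{\bf O2.}]
For the model set \eqref{Model} and for all $R$, $\La$, and $Q$,
\[
\mr \le \mrl \le \mu_* \, \mr \le 1.25 \, \mr ,
\]
and $\mu_*$ cannot be replaced by a smaller constant.

\item[{\bf B1.}]
For an intersection of two sets of the form \eqref{Model}, one has $\mrl \le 2 \mu_* \mr$,
but $\mrl > \mu_* \mr$ can occur, already in $\bR^2$.

\item[{\bf B2.}]
If $\La$ is drawn at random and revealed along with the data,
then $\mrl > \mu_* \mr$ can occur, already in $\bR$.
\end{enumerate}

Here is how these statements relate to earlier work.
The determination of $\mrl$ over an ellipsoid is an old subject.
The optimal linear map is a Bayes rule for a least favorable covariance operator,
and the accompanying optimality conditions go back to \citet{Lau75} and \citet{Pil86}.
Proposition~\ref{PropReg} and Lemma~\ref{LemCertificate} belong to this theory and are proved only for completeness.
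What we add in item~{\bf O1} is the formula in terms of framed boxes.
It contains the hardest one-dimensional subproblem of \citet{Don94}
and, for ellipsoids, the hardest rectangular subproblem of \citet{DLM90}.

Item~{\bf O2} is the main result.
In the diagonal case, it is due to \citet{DLM90},
and the ratio $\mrl/\mr$ even tends to one in the asymptotic regime of \citet{Pin80}.
For regression under covariate shift, \citet{LHL21} obtained the factor $1.25$
when the two covariance matrices commute or the target one has rank one,
which are again the two classical situations.
Without such assumptions, \citet{JN18} proved near-optimality of linear maps up to logarithmic factors,
for a class of model sets that includes intersections of ellipsoids.
For one ellipsoid, the best general constant we are aware of is the factor $4$ of \citet{PWX24}.
Both works derive their lower bounds from Gaussian priors, which have to be shrunk or truncated to fit in $\cK$.

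Our route uses an inscribed box instead, and has a parallel in \citet{FL23}.
They use the multipliers of one semidefinite program twice, to tune the regularization and to certify its optimality.
Their extremal element is an eigenvector of the operator built from these multipliers,
and orthogonality relations make both of its signs admissible.
With Gaussian noise, several such eigenvectors $h_1,\ldots,h_k$ are needed, and orthogonality makes all sums $\sum_i \pm h_i$ admissible.
The apparent obstacle is that neither the vectors $\La h_i$ nor the vectors $Q h_i$ are orthogonal,
so the estimation problem on the box is not a product of scalar problems.
However, the \emph{biases} of the optimal linear map at the $h_i$ are orthogonal.
Once the error is measured in these directions,
the coordinatewise argument familiar from \citet{Ass83} loses only the scalar factor $\mu_*$.

Items~{\bf B1} and~{\bf B2} show that the hypotheses of item~{\bf O2} cannot simply be dropped.
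The first one marks a difference with the deterministic theory,
where linear maps remain optimal for two ellipsoids \citep{FL24}.
The second one concerns the wider setting in which \citet{PWX24} proved their factor $4$;
see also \citet{CVV20} for worst-case estimation from randomly collected exact data.
We do not determine the best constants in these two settings.

Section~\ref{SecTech} collects the classical facts that are used later.
Items~{\bf O1} and~{\bf O2} are proved in Section~\ref{SecOne},
and items~{\bf B1} and~{\bf B2} in Section~\ref{SecBeyond}.
An appendix writes out the semidefinite program and extends item~{\bf O2} to noise whose law is only partly known.

\section{Technical Preparation}
\label{SecTech}

We recall two results from decision theory and then describe the regularization maps that will be optimized.

\subsection{Least favorable priors}

For a probability measure $\nu$ on $[-1,1]$, let
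\[
\rho(\tau,\nu) := \inf_{\delta: \bR \to \bR} \bE \big( t - \delta(\tau t + \xi) \big)^2,
\qquad t \sim \nu \mbox{ independent of } \xi,
\]
be the Bayes risk in the scalar problem.
Part (i) below goes back to \citet{Gho64} and part (ii) is in \citep{DLM90}.
Both are presented in \citep[Chapter~4]{Joh19}.

\begin{thm}
\label{ThmScalar}
(i) For each $\tau > 0$, one has $\max_\nu \rho(\tau,\nu) = \rho(\tau)$.
The maximizer $\nu_\tau$ is unique, symmetric, and finitely supported.\\
(ii) The supremum in \eqref{DefMu} is attained at some $\tau_* \in (0,\infty)$, and $1 < \mu_* \le 1.25$.
\end{thm}

For $\tau = 0$, we let $\nu_0$ be uniform on $\{-1,1\}$, so that $\rho(0,\nu_0) = \rho(0) = 1$.

The next result is the minimax theorem of \citet{Wal50} in a special case.
It is used in Section~\ref{SecBeyond} only.

\begin{thm}
\label{ThmWald}
Let $H$ and $Z$ be finite dimensional, let $m < \infty$, and let $\cK \subseteq H$ be any compact set.
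Suppose that $\La$ is fixed, or that it is drawn independently of $f$ and $\xi$ from a finite set and then revealed.
Then $\mr$ is the maximum, over all probability measures $\pi$ on $\cK$, of the Bayes risk
\[
\bE \big\| Qf - \bE [ Qf \,|\, \La, y ] \big\|^2, \qquad f \sim \pi .
\]
\end{thm}

The probability measures on $\cK$ form a compact set in the weak topology, and the Bayes risk is upper semicontinuous on this set.
Indeed, it is the infimum over bounded maps $\Delta$ of the integrals, with respect to $\pi$,
of the continuous functions $f \mapsto \bE\|Qf - \Delta(y)\|^2$.

\subsection{Regularization}

In this subsection, $H$ is finite dimensional.
The role of the regularization parameter is played by a positive semidefinite operator $\Sigma$ on $H$.
For a linear map $\Delta$, we set
\[
\Phi(\Delta,\Sigma) := \tr \big( (Q - \Delta\La) \Sigma (Q - \Delta\La)^* \big) + \|\Delta\|_F^2 .
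\]
This is the mean squared error of $\Delta$ when $f$ is random, independent of $\xi$, and satisfies $\bE[ff^*] = \Sigma$.
The eigenvalues of $\Sigma \La^* \La$ are nonnegative, so we may define
\begin{equation}
\label{DefReg}
B_\Sigma := Q (\Id + \Sigma \La^*\La)^{-1},
\qquad
\Delta_\Sigma := B_\Sigma \Sigma \La^*,
\qquad
\varphi(\Sigma) := \tr ( B_\Sigma \Sigma Q^* ).
\end{equation}
All three depend continuously on $\Sigma$.
When $m < \infty$, the normal equations show that $\Delta_\Sigma y = Q f_\Sigma$, where $f_\Sigma$ solves the regularization program
\[
\underset{f \in \ran(\Sigma)}{\rm minimize} \; \langle \Sigma^\dagger f, f \rangle + \|\La f - y\|^2 .
\]

\begin{prop}
\label{PropReg}
For every $\Sigma \succeq 0$, one has $Q - \Delta_\Sigma \La = B_\Sigma$ and
\[
\min_{\Delta \text{ linear}} \Phi(\Delta,\Sigma) = \Phi(\Delta_\Sigma,\Sigma) = \varphi(\Sigma).
\]
\end{prop}

\begin{proof}
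The first claim follows from $Q = B_\Sigma (\Id + \Sigma\La^*\La) = B_\Sigma + \Delta_\Sigma \La$.
It implies that
\[
\Phi(\Delta_\Sigma,\Sigma)
= \tr \big( B_\Sigma \Sigma (\Id + \La^*\La\Sigma) B_\Sigma^* \big)
= \tr ( B_\Sigma \Sigma Q^* ) = \varphi(\Sigma).
\]
For a Hilbert--Schmidt operator $D$, expanding the squares gives
\[
\Phi(\Delta_\Sigma + D,\Sigma) - \Phi(\Delta_\Sigma,\Sigma)
= 2 \tr \big( (\Delta_\Sigma - B_\Sigma \Sigma \La^*) D^* \big) + \tr ( D \La \Sigma \La^* D^* ) + \|D\|_F^2 .
\]
The first term on the right vanishes by \eqref{DefReg}, and the other two are nonnegative.
\end{proof}

\section{One Ellipsoid}
\label{SecOne}

This section proves items~{\bf O1} and~{\bf O2}.
We first treat a bounded ellipsoid in finite dimensions and then pass to the general case by approximation.

\subsection{Finite dimensions}

Assume that $H$ is finite dimensional and that $R$ is injective.
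After taking $\|Rf\|$ as the norm of $H$, the set $\cK$ is the unit ball.
No assumption is made on $Z$ or $m$.
Let
\[
\cS := \{ \Sigma \succeq 0 : \tr(\Sigma) = 1 \}.
\]
The continuous function $\varphi$ attains its maximum on this compact set.
Finding a maximizer is a semidefinite program, as explained in the appendix.

\begin{thm}
\label{ThmFinite}
Let $\cK$ be the unit ball of a finite-dimensional Hilbert space and let $\Sigma_\flat$ maximize $\varphi$ on $\cS$.
Then there is a framed box in $\cK$ whose value equals $\risk(\Delta_{\Sigma_\flat})$.
Consequently,
\[
\risk(\Delta_{\Sigma_\flat}) = \mrl \le \mu_* \, \mr .
\]
\end{thm}

We prepare the proof with three lemmas.
The first one bounds both minimax risks from below by means of an arbitrary framed box.
It holds in any dimension and for any model set.

\begin{lem}
\label{LemLower}
Let $(h_i,z_i)_{i \le k}$ be a framed box in $\cK$.
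With $\tau_i := \|\La h_i\|$ and $\kappa_i := \langle Q h_i, z_i \rangle$, one has
\begin{equation}
\label{TwoLower}
\mrl \ge \sum_{i=1}^k \frac{\kappa_i^2}{1+\tau_i^2}
\qquad \mbox{and} \qquad
\mr \ge \sum_{i=1}^k \kappa_i^2 \, \rho(\tau_i) \ge \frac{1}{\mu_*} \sum_{i=1}^k \frac{\kappa_i^2}{1+\tau_i^2} .
\end{equation}
\end{lem}

\begin{proof}
Let $\Delta$ be linear and put $B := Q - \Delta\La$.
Averaging $\|Bf\|^2$ over the points $f = \sum_i \pm h_i$ of $\cK$, we obtain from \eqref{LinRisk} that
\[
\risk(\Delta) \ge \sum_{i=1}^k \|B h_i\|^2 + \|\Delta\|_F^2
\ge \sum_{i=1}^k \big( \langle B h_i, z_i \rangle^2 + \|\Delta^* z_i\|^2 \big).
\]
Since $\kappa_i = \langle B h_i, z_i \rangle + \langle \La h_i, \Delta^* z_i \rangle$,
the Cauchy--Schwarz inequality shows that the $i$th summand on the right is at least $\kappa_i^2/(1+\tau_i^2)$.
This proves the bound on $\mrl$.

Now let $\Delta$ be any measurable map.
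Draw $t_1,\ldots,t_k$ independently of each other and of $\xi$, with $t_i \sim \nu_{\tau_i}$.
Then $f := \sum_i t_i h_i$ belongs to $\cK$.
With $y = \La f + \xi$, Bessel's inequality gives
\begin{equation}
\label{Bessel}
\risk(\Delta) \ge \bE \|Qf - \Delta(y)\|^2 \ge \sum_{i=1}^k \bE \langle Qf - \Delta(y), z_i \rangle^2 .
\end{equation}
Fix an index $i$ and suppose first that $\tau_i > 0$.
Put $u := \La h_i / \tau_i$, $\xi' := \sum_j u_j \xi_j$, and $\xi'' := \xi - \xi' u$.
The variable $\xi'$ is standard normal.
It is uncorrelated with every entry of $\xi''$ and jointly Gaussian with them, hence independent of $\xi''$.
We have
\begin{align*}
y & = (\tau_i t_i + \xi') \, u + \Big( \xi'' + \sum_{j \ne i} t_j \La h_j \Big), \\
\langle Qf, z_i \rangle & = \kappa_i t_i + \sum_{j \ne i} t_j \langle Q h_j, z_i \rangle .
\end{align*}
Condition on $\xi''$ and on all $t_j$ with $j \ne i$.
This does not change the law of $(t_i,\xi')$,
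and $\langle Qf - \Delta(y), z_i \rangle$ takes the form $\kappa_i t_i - \delta(\tau_i t_i + \xi')$ for some measurable function $\delta$.
Its conditional mean square is therefore at least $\kappa_i^2 \rho(\tau_i,\nu_{\tau_i}) = \kappa_i^2 \rho(\tau_i)$.
If $\tau_i = 0$, then $t_i$ is independent of $y$ and of the other $t_j$, and the same bound holds with $\rho(0) = 1$.
Substituting into \eqref{Bessel} proves the first bound on $\mr$.
The second one follows from \eqref{DefMu}.
\end{proof}

The second lemma produces a multiplier $c$ for the constraint $\|f\|^2 \le 1$.
As in the S-procedure, this multiplier certifies the worst-case bias of the regularization map.
From now on, we abbreviate $B_{\Sigma_\flat}$ to $B_\flat$ and $\Delta_{\Sigma_\flat}$ to $\Delta_\flat$.

\begin{lem}
\label{LemCertificate}
With $c := \tr ( B_\flat \Sigma_\flat B_\flat^* )$, one has
\begin{equation}
\label{Certificate}
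B_\flat^* B_\flat \preceq c \, \Id,
\qquad
B_\flat^* B_\flat \Sigma_\flat = c \, \Sigma_\flat,
\qquad
\risk(\Delta_\flat) = c + \|\Delta_\flat\|_F^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $v \in H$ be a unit vector and, for $s \in (0,1)$, let $\Sigma_s := (1-s)\Sigma_\flat + s \, vv^* \in \cS$.
The function $\Phi$ is affine in its second argument.
By the maximality of $\Sigma_\flat$ and by Proposition~\ref{PropReg},
\begin{align*}
\varphi(\Sigma_\flat) \ge \varphi(\Sigma_s)
& = (1-s) \, \Phi(\Delta_{\Sigma_s},\Sigma_\flat) + s \, \Phi(\Delta_{\Sigma_s}, vv^*) \\
& \ge (1-s) \, \varphi(\Sigma_\flat) + s \, \Phi(\Delta_{\Sigma_s}, vv^*).
\end{align*}
Thus $\Phi(\Delta_{\Sigma_s}, vv^*) \le \varphi(\Sigma_\flat)$.
Letting $s \to 0$, we arrive at
\[
\|B_\flat v\|^2 + \|\Delta_\flat\|_F^2 \le \varphi(\Sigma_\flat) = c + \|\Delta_\flat\|_F^2 ,
\]
which is the first claim.
The positive semidefinite operators $c \, \Id - B_\flat^* B_\flat$ and $\Sigma_\flat$ have a product of trace zero, by the definition of $c$.
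Their product therefore vanishes, which is the second claim.
The first two claims show that the largest eigenvalue of $B_\flat^* B_\flat$ is $c$,
so the third one follows from \eqref{LinRisk}.
\end{proof}

The third lemma extracts a framed box from this certificate.

\begin{lem}
\label{LemBox}
Assume that $c > 0$.
Write $\Sigma_\flat = \sum_{i=1}^k a_i v_i v_i^*$ with $a_i > 0$ and $(v_1,\ldots,v_k)$ orthonormal, and set
\[
h_i := \sqrt{a_i} \, v_i
\qquad \mbox{and} \qquad
z_i := \frac{1}{\sqrt{c}} B_\flat v_i .
\]
Then $(h_i,z_i)_{i \le k}$ is a framed box in $\cK$ and its value is $c + \|\Delta_\flat\|_F^2$.
\end{lem}

\begin{proof}
For $t \in [-1,1]^k$, we have $\|\sum_i t_i h_i\|^2 = \sum_i t_i^2 a_i \le 1$, so the box lies in $\cK$.
The second identity in \eqref{Certificate} gives $B_\flat^* B_\flat v_i = c \, v_i$.
It follows that the $z_i$ are orthonormal and that $B_\flat^* z_i = \sqrt{c} \, v_i$.
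From $\Delta_\flat = B_\flat \Sigma_\flat \La^*$, we then deduce that the range of $\Delta_\flat$ lies in the span of the $z_i$ and that
\[
\Delta_\flat^* z_i = \La \Sigma_\flat B_\flat^* z_i = \sqrt{c} \, a_i \La v_i = \sqrt{c a_i} \, \La h_i .
\]
With $\tau_i = \|\La h_i\|$, this has two consequences.
First,
\[
\|\Delta_\flat\|_F^2 = \sum_{i=1}^k \|\Delta_\flat^* z_i\|^2 = \sum_{i=1}^k c \, a_i \tau_i^2 .
\]
Second, because $Q = B_\flat + \Delta_\flat \La$,
\[
\langle Q h_i, z_i \rangle
= \langle B_\flat h_i, z_i \rangle + \langle \La h_i, \Delta_\flat^* z_i \rangle
= \sqrt{c a_i} \, (1 + \tau_i^2).
\]
The value \eqref{Value} is therefore $\sum_i c \, a_i (1+\tau_i^2) = c + \|\Delta_\flat\|_F^2$.
\end{proof}

It only remains to combine the three lemmas.

\begin{proof}[Proof of Theorem~\ref{ThmFinite}]
If $c = 0$, then $B_\flat = 0$ by \eqref{Certificate}, hence $Q = 0$ by \eqref{DefReg}.
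All the quantities in the statement then vanish, and the empty box will do.
If $c > 0$, then Lemmas~\ref{LemCertificate} and~\ref{LemBox} provide a framed box of value $\risk(\Delta_\flat)$.
Applied to this box, Lemma~\ref{LemLower} gives $\mrl \ge \risk(\Delta_\flat)$ and $\mu_* \mr \ge \risk(\Delta_\flat)$.
Since $\Delta_\flat$ is linear, the first of these inequalities is an equality.
\end{proof}

\begin{rk}
The proof gives a bound adapted to each instance.
Keeping $\rho(\tau_i)$ in \eqref{TwoLower}, we find for $Q \ne 0$ that
\[
\frac{\mr}{\mrl} \ge \sum_{i=1}^k \frac{w_i}{\mu(\tau_i)},
\qquad \mbox{where} \quad
w_i := \frac{a_i (1+\tau_i^2)}{\sum_j a_j (1+\tau_j^2)} .
\]
The weights $w_i$ and the signal-to-noise ratios $\tau_i$ are read from $\Sigma_\flat$.
The product measure of the $\nu_{\tau_i}$ on the box is an explicit prior whose Bayes risk is at least $\mr / \mu_*$.
\end{rk}

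\subsection{Arbitrary dimensions}

We return to the setting of the introduction, in which $H$ may be infinite dimensional and $R$ may have a kernel.
The next theorem completes items~{\bf O1} and~{\bf O2}.

\begin{thm}
\label{ThmGeneral}
Let $\cK$ be given by \eqref{Model}, and let $\beta \in [0,\infty]$ be the supremum of the values of all framed boxes in $\cK$.
Then
\[
\mr \le \mrl = \beta \le \mu_* \, \mr .
\]
If $\beta$ is finite, then some linear map has risk $\beta$.
No constant smaller than $\mu_*$ is valid for all $R$, $\La$, and $Q$.
\end{thm}

\begin{proof}
Lemma~\ref{LemLower} gives $\beta \le \mrl$ and $\beta \le \mu_* \mr$, while $\mr \le \mrl$ is clear.
We may thus assume that $\beta < \infty$, and we need a linear map with risk at most $\beta$.

Choose finite-dimensional subspaces $H_1 \subseteq H_2 \subseteq \cdots$ whose union is dense in $H$, and set
\[
\cK_n := \{ f \in H_n : \|Rf\|^2 + \|f\|^2/n \le 1 \}.
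\]
These sets increase and are contained in $\cK$.
Their union is dense in $\cK$.
Indeed, each element of $\cK$ is a limit of elements $g \in \bigcup_n H_n$ with $\|Rg\| < 1$,
and each such $g$ belongs to $\cK_n$ for $n$ large.

The set $\cK_n$ is the unit ball of a Hilbert norm on $H_n$.
By Theorem~\ref{ThmFinite}, there is a linear map $\Delta_n$ whose risk over $\cK_n$ is the value of a framed box in $\cK_n \subseteq \cK$.
Hence
\begin{equation}
\label{Approx}
\|Qf - \Delta_n \La f\|^2 + \|\Delta_n\|_F^2 \le \beta
\qquad \mbox{for all } f \in \cK_n .
\end{equation}
In particular, $(\Delta_n)$ is bounded in the Hilbert space of Hilbert--Schmidt operators,
so a subsequence converges weakly to some $\Delta$.
For fixed $f$, the left-hand side of \eqref{Approx} is a convex and continuous function of $\Delta_n$,
and is therefore weakly lower semicontinuous.
It follows that $\|Qf - \Delta \La f\|^2 + \|\Delta\|_F^2 \le \beta$ for all $f \in \bigcup_n \cK_n$,
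and by density for all $f \in \cK$.
In view of \eqref{LinRisk}, this means that $\risk(\Delta) \le \beta$.

For the last assertion, take $H = Z = \bR$, $m=1$, $R = Q = 1$, and $\La = \tau_*$.
Then $\mrl / \mr = \mu(\tau_*) = \mu_*$.
\end{proof}

\begin{rk}
Let $H$ be a separable reproducing kernel Hilbert space that embeds boundedly into $L_2(P)$,
and let the data be noisy values of $f$ at finitely many given points.
By Theorem~\ref{ThmGeneral}, the best linear smoother is within a factor $1.25$ of the minimax squared $L_2(P)$-error over any ball of $H$.
This holds for every kernel, every choice of points, every noise level, and every $P$.
For the linear kernel, it removes the commutation and rank assumptions from the fixed-design covariate shift bound of \citet{LHL21}.
\end{rk}

\section{Beyond One Ellipsoid}
\label{SecBeyond}

This section proves items~{\bf B1} and~{\bf B2}.
Both counterexamples start from the extremal scalar problem and add a second term of small weight to the loss.
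Priors that are least favorable for the first term turn out to be poor for the second one.
The following lemma converts this into a strict inequality.

\begin{lem}
\label{LemPerturb}
Let $F_1$ and $F_2$ be real-valued upper semicontinuous functions on a compact space, and let $L_1, L_2 \in \bR$.
Suppose that $F_1 \le L_1$ everywhere and that $F_2 < L_2$ at each point where $F_1 = L_1$.
Then $\max ( F_1 + s F_2 ) < L_1 + s L_2$ for all sufficiently small $s > 0$.
\end{lem}

\begin{proof}
The maximum is attained, so it is enough to prove the inequality at each point.
It is clear at points where $F_2 < L_2$.
The remaining set $\{ F_2 \ge L_2 \}$ is compact and $F_1 < L_1$ on it,
so there is $\gamma > 0$ such that $F_1 \le L_1 - \gamma$ on it.
The inequality holds there as soon as $s (\max F_2 - L_2) < \gamma$.
\end{proof}

Throughout the section, we write $\tau := \tau_*$ and $\nu := \nu_{\tau_*}$, so that
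\begin{equation}
\label{Extremal}
\rho(\tau) = \rho(\tau,\nu) = \frac{1}{\mu_* (1+\tau^2)} .
\end{equation}
Since this number is positive, the finite and symmetric support of $\nu$ has a largest element $t_0 \in (0,1]$.

\subsection{Two ellipsoids}

Here the model set is
\begin{equation}
\label{ModelTwo}
\cK = \{ f \in H : \|R_1 f\| \le 1 \mbox{ and } \|R_2 f\| \le 1 \}.
\end{equation}
This covers data that contain a deterministic error $e$ bounded in $\ell_2$ on top of the Gaussian noise,
since the pair $(f,e)$ can be treated as the unknown.

\begin{thm}
\label{ThmTwo}
For every model set of the form \eqref{ModelTwo}, one has $\mrl \le 2 \mu_* \mr$.
Moreover, there is an instance with $H = Z = \bR^2$ and $m = 2$ for which $\mrl > \mu_* \mr$.
\end{thm}

The construction relies on a rigidity property of the scalar problem.

\begin{lem}
\label{LemRigid}
Let $(t,v)$ be a random vector with $|t| \le 1$, and let $\theta > 0$.
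Put $y_1 = \tau t + \xi_1$ and $y_2 = \theta v + \xi_2$, where $\xi_1,\xi_2$ are standard normal, independent of each other and of $(t,v)$.
Then $\bE \Var(t \,|\, y_1,y_2) \le \rho(\tau)$.
If equality holds, then $t \sim \nu$ and $v$ is independent of $t$.
\end{lem}

\begin{proof}
We have $\bE \Var(t \,|\, y_1,y_2) \le \bE \Var(t \,|\, y_1) \le \rho(\tau)$.
Suppose that both inequalities are equalities.
The second one forces $t \sim \nu$, by Theorem~\ref{ThmScalar}.
The first one forces $\bE[t \,|\, y_1,y_2] = \bE[t \,|\, y_1]$ almost surely.

Let $t_1,\ldots,t_J$ be the atoms of $\nu$,
and let $p_j$ be the density of $y_2$ given $t = t_j$, which is positive and continuous.
By Bayes' formula,
\[
\tau \, \bE[t \,|\, y_1,y_2] = \frac{\partial}{\partial y_1} \ln M(y_1,y_2),
\qquad
M(y_1,y_2) := \sum_{j=1}^J \nu(\{t_j\}) \, e^{-\tau^2 t_j^2/2} \, p_j(y_2) \, e^{\tau t_j y_1}.
\]
This continuous function of $(y_1,y_2)$ does not depend on $y_2$.
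Therefore $M(y_1,y_2) = M(y_1,0) \, N(y_2)$ for some function $N$.
The exponentials $y_1 \mapsto e^{\tau t_j y_1}$ are linearly independent, so $p_j(y_2) = p_j(0) N(y_2)$ for every $j$.
Being proportional probability densities, the $p_j$ all coincide.
Since the characteristic function of $\xi_2$ has no zeros, the law of $v$ given $t = t_j$ does not depend on $j$ either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmTwo}]
For the first assertion, consider the ellipsoid $\cE := \{ f : \|R_1 f\|^2 + \|R_2 f\|^2 \le 1 \}$,
which satisfies $\cE \subseteq \cK \subseteq \sqrt{2} \, \cE$.
By \eqref{LinRisk}, dilating the model set by $\sqrt{2}$ at most doubles the risk of a linear map.
Displaying the model set as an argument, Theorem~\ref{ThmGeneral} gives
\[
\mrl(\cK) \le 2 \, \mrl(\cE) \le 2 \mu_* \, \mr(\cE) \le 2 \mu_* \, \mr(\cK).
\]

For the second assertion, set
\[
a := t_0/2, \qquad b := \sqrt{1-a^2}, \qquad \ell := 1 - a t_0, \qquad \theta := \tau/\ell .
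\]
We have $0 < \ell < b$, because $b^2 - \ell^2 = a \big( 2 t_0 - a (1+t_0^2) \big) > 0$.
Writing $f = (t,v) \in \bR^2$, we define
\[
\cK := \{ |t| \le 1, \; |at + v| \le 1 \},
\qquad
\La f := (\tau t, \theta v),
\qquad
Qf := \big( q_1(f), \sqrt{s} \, q_2(f) \big),
\]
where $s > 0$ will be small and
\[
q_1(f) := (1+\tau^2) \, t,
\qquad
q_2(f) := a (1+\tau^2) \, t + (1 + \theta^2 b^2) \, v .
\]

We begin with linear maps.
Let $t$ and $x$ be random signs with $\bE[tx] = a$, and let $v := x - at$.
Then $f = (t,v)$ belongs to $\cK$ and $\bE[ff^*] = \Sigma := {\rm diag}(1,b^2)$.
By Proposition~\ref{PropReg}, every linear map has risk at least $\varphi(\Sigma)$.
Since
\[
(\Id + \Sigma\La^*\La)^{-1} \Sigma = {\rm diag} \Big( \frac{1}{1+\tau^2}, \frac{b^2}{1+\theta^2 b^2} \Big),
\]
this reads
\begin{equation}
\label{LinTwo}
\mrl \ge L_1 + s L_2,
\qquad
L_1 := 1+\tau^2,
\quad
L_2 := a^2 (1+\tau^2) + b^2 (1+\theta^2 b^2).
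\end{equation}

We turn to arbitrary maps.
For a probability measure $\pi$ on $\cK$ and for $j = 1,2$, let $F_j(\pi) := \mu_* \, \bE \Var( q_j(f) \,|\, y )$ with $f \sim \pi$.
Theorem~\ref{ThmWald} gives $\mu_* \mr = \max_\pi ( F_1(\pi) + s F_2(\pi) )$.
By Lemma~\ref{LemRigid} and \eqref{Extremal}, we have $F_1 \le L_1$.
Suppose that $F_1(\pi) = L_1$.
Then $t \sim \nu$ and $v$ is independent of $t$.
Both $t_0$ and $-t_0$ are atoms of $\nu$, so $|v \pm a t_0| \le 1$ almost surely, that is, $|v| \le \ell$.
As $\theta \ell = \tau$, it follows that
\[
\bE \Var(v \,|\, y_2) \le \ell^2 \rho(\tau) = \frac{1}{\mu_*} \, \frac{\ell^2}{1+\theta^2 \ell^2} < \frac{1}{\mu_*} \, \frac{b^2}{1+\theta^2 b^2} .
\]
The pairs $(t,y_1)$ and $(v,y_2)$ are independent, and therefore
\[
F_2(\pi)
= \mu_* a^2 (1+\tau^2)^2 \rho(\tau) + \mu_* (1+\theta^2 b^2)^2 \, \bE \Var(v \,|\, y_2)
< L_2 .
\]
Lemma~\ref{LemPerturb} now shows that $\mu_* \mr < L_1 + s L_2$ for small $s$.
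Together with \eqref{LinTwo}, this gives $\mu_* \mr < \mrl$.
\end{proof}

\subsection{Random observations}

In this last subsection, $\La$ is random and independent of $\xi$.
A recovery map may depend on $\La$, and it is called linear if it is linear in $y$ for each value of $\La$.
The expectation in the definition of the risk is taken over $\La$ and $\xi$, before the supremum over $f$.

\begin{thm}
\label{ThmRandom}
There is an instance with $\cK = [-1,1]$, $Q = 1$, $m=1$, and $\La$ taking two values, for which $\mrl > \mu_* \mr$.
\end{thm}

\begin{proof}
Let $d > 0$ be the smallest distance between two atoms of $\nu$.
When $t \sim \nu$, rounding $(\theta t + \xi)/\theta$ to the nearest atom recovers $t$ unless $|\xi| \ge \theta d/2$.
Thus $\rho(\theta,\nu) \le 4 \, \mathbb{P}(|\xi| \ge \theta d/2)$, and we can fix $\theta$ so large that
\begin{equation}
\label{LargeTheta}
\mu_* \, \rho(\theta,\nu) < \frac{1}{1+\theta^2} .
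\end{equation}
Let $\La$ equal $\tau$ with probability $1/(1+s)$ and $\theta$ with probability $s/(1+s)$.
Proposition~\ref{PropReg}, applied with $\Sigma = 1$ to each value of $\La$, and Theorem~\ref{ThmWald} give
\[
(1+s) \, \mrl \ge \frac{1}{1+\tau^2} + \frac{s}{1+\theta^2}
\qquad \mbox{and} \qquad
(1+s) \, \mr = \max_\pi \big( \rho(\tau,\pi) + s \, \rho(\theta,\pi) \big).
\]
By Theorem~\ref{ThmScalar} and \eqref{Extremal}, we have $\mu_* \rho(\tau,\pi) \le 1/(1+\tau^2)$, with equality only for $\pi = \nu$.
In view of \eqref{LargeTheta}, Lemma~\ref{LemPerturb} applies to
$F_1 = \mu_* \rho(\tau,\cdot)$ and $F_2 = \mu_* \rho(\theta,\cdot)$,
with $L_1 = 1/(1+\tau^2)$ and $L_2 = 1/(1+\theta^2)$.
It yields $\mu_* \mr < \mrl$ for small $s > 0$.
\end{proof}

\section*{Appendix}

Two complements announced in the introduction are given here.
In both, $H$ and $Z$ are finite dimensional, $m$ is finite, and $\cK$ is the unit ball of $H$.

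\paragraph{Computation of the regularization operator.}
The identity $(\Id + \Sigma\La^*\La)^{-1} = \Id - \Sigma\La^*(\Id + \La\Sigma\La^*)^{-1}\La$ turns \eqref{DefReg} into
\[
\varphi(\Sigma) = \tr(Q\Sigma Q^*) - \tr \big( Q\Sigma\La^* (\Id + \La\Sigma\La^*)^{-1} \La\Sigma Q^* \big).
\]
By taking a Schur complement, we see that $\Sigma_\flat$ is obtained from the semidefinite program
\[
\underset{\Sigma,\,T}{\rm maximize} \; \tr(Q\Sigma Q^*) - \tr(T)
\qquad \mbox{subject to} \quad
\Sigma \succeq 0, \quad \tr(\Sigma) = 1, \quad
\begin{bmatrix}
T & Q\Sigma\La^* \\
\La\Sigma Q^* & \Id + \La\Sigma\La^*
\end{bmatrix} \succeq 0 .
\]
Its optimal value is $\mrl$.
By Theorem~\ref{ThmFinite}, the minimax risk over all maps lies between $0.8$ times this value and the value itself.

\paragraph{Noise with a partly known law.}
Let $\cC$ be a compact convex set of covariance matrices that contains a positive definite matrix $\Gamma_0$.
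Suppose that $\xi$ is only known to be centered with covariance in $\cC$,
and include the supremum over all such laws in the definition of the risk.
We claim that $\mrl \le \mu_* \mr$ still holds.

Write $\|\cdot\|_{\rm op}$ for the operator norm.
The function $\|Q - \Delta\La\|_{\rm op}^2 + \tr(\Delta\Gamma\Delta^*)$ is continuous, convex in $\Delta$, and affine in $\Gamma$.
Since $\cC$ is compact and convex, the minimax theorem of \citet{Sio58} gives
\[
\mrl = \sup_{\Gamma \in \cC} \psi(\Gamma),
\qquad
\psi(\Gamma) := \inf_{\Delta \text{ linear}} \big( \|Q - \Delta\La\|_{\rm op}^2 + \tr(\Delta\Gamma\Delta^*) \big).
\]
The function $\psi$ is concave and nonnegative, so $\psi((1-s)\Gamma + s\Gamma_0) \ge (1-s)\psi(\Gamma)$ for $s \in (0,1)$.
The supremum can thus be restricted to positive definite $\Gamma$.
For such $\Gamma$, Theorem~\ref{ThmFinite} applied to $\Gamma^{-1/2}\La$ shows that
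$\psi(\Gamma)$ is at most $\mu_*$ times the minimax risk under Gaussian noise with covariance $\Gamma$.
This noise is among the admissible ones, so $\psi(\Gamma) \le \mu_* \mr$, and the claim follows.

\end{document}
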